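\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{obs}[thm]{Observation}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathcal G}
\DeclareMathOperator{\Fix}{Fix}

\title{Taut foliations, left orders, and surgeries on $(1,1)$-knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every closed orientable $3$-manifold with a co-oriented taut foliation has left-orderable fundamental group. Consequently the diagrammatic criterion of Lyu and Nie also decides left-orderability, and the L-space conjecture holds for surgeries on $(1,1)$-knots in $S^1\times S^2$ and in $S^3$.
\end{abstract}

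\maketitle

\section{Introduction}

The L-space conjecture~\cite{BGW,Juh} predicts that three properties of an irreducible rational homology $3$-sphere $Y$ are equivalent: $Y$ is not a Heegaard Floer L-space, $Y$ has a co-oriented taut foliation, and $\pi_1(Y)$ is left-orderable. (By convention, the trivial group is not left-orderable.) The second property is known to imply the first~\cite{OS,Bow,KR}.

Surgeries on $(1,1)$-knots are a natural test case. Such a knot is encoded by two curves on a torus with two basepoints. The diagram is \textit{reduced} if each bigon contains a basepoint. A reduced diagram is \textit{coherent} if the curves can be oriented so that each embedded bigon is bounded by an oriented loop. Greene, Lewallen and Vafaee~\cite{GLV} proved that coherence characterizes the L-space knots among $(1,1)$-knots in $S^3$ and lens spaces. Lyu and Nie treated the remaining ambient manifold.

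\begin{thm}[\cite{LN}, Theorem 1.4, Propositions 2.4 and 3.1]\label{thm:LN}
Let $K\subset S^1\times S^2$ be given by a reduced $(1,1)$-diagram, and suppose $K$ is not the local unknot. If the diagram is coherent, all non-trivial surgeries on $K$ are L-spaces. If it is incoherent, they all have co-oriented taut foliations.
\end{thm}

We add the third property of the conjecture to this criterion.

\begin{thm}\label{thm:knots}
Let $K$ be as in Theorem~\ref{thm:LN}, and let $Y$ be any non-trivial surgery on $K$. The following are equivalent:
\begin{enumerate}[(1)]
\item the diagram is incoherent;
\item $Y$ is not an L-space;
\item $Y$ has a co-oriented taut foliation;
\item $\pi_1(Y)$ is left-orderable.
\end{enumerate}
\end{thm}

The new implication is (3)$\Rightarrow$(4), and it needs no hypothesis on the manifold. Our main theorem thus proves one of the implications of the L-space conjecture in general. Foliations are only assumed to be $C^0$, and \textit{taut} means that every leaf meets a closed transversal.

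\begin{thm}\label{thm:main}
If a closed, connected, orientable $3$-manifold has a co-oriented taut foliation, then its fundamental group is left-orderable.
\end{thm}

This was known for manifolds with $b_1>0$ and for $\R$-covered foliations~\cite{BRW}, for foliations with vanishing Euler class~\cite{CD,BH}, and for graph manifolds~\cite{BC1}. Zung~\cite{Zun} and Zhao~\cite{Zh3} proved it for families of fillings of pseudo-Anosov mapping tori. Zhao also proved it for foliations with one-sided branching~\cite{Zh1} or with orderable cataclysms~\cite{Zh2}. The last result is the closest to ours. It applies when the sets of non-separated leaves in the universal cover have invariant linear orders, which can fail~\cite[Example 3.7]{CD}.

We remove this obstruction in two steps. First we perturb the foliation until all leaves are planes or annuli. Then we fold the offending branches of the leaf space together by generic maps, and pass to a maximal quotient. Gluing branches of a leaf space is also the idea behind~\cite{Zun}. Genericity keeps point stabilizers abelian, and this lets us repeat the operation indefinitely. For toroidal manifolds we use the slope detection framework of Boyer and Clay~\cite{BC1,BC2}.

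Section~\ref{sec:perturb} carries out the perturbation, and Section~\ref{sec:fold} the folding, for hyperbolic manifolds. Section~\ref{sec:JSJ} deals with the JSJ decomposition and ends with the proof of Theorem~\ref{thm:main}. Section~\ref{sec:knots} contains Theorem~\ref{thm:knots}, other applications, and the case of $(1,1)$-knots that remains open.

\section{Taut foliations give almost free actions}\label{sec:perturb}

\begin{defn}
A \textit{leaf space} is a connected, simply connected, second countable, oriented $1$-manifold, possibly non-Hausdorff. All groups are countable and act preserving orientation. An action is \textit{almost free} if all point stabilizers are cyclic, and are trivial outside a meager set.
\end{defn}

The goal of this section is the following.

\begin{prop}\label{prop:perturb}
If a rational homology $3$-sphere $M$ has a co-oriented taut foliation, then $\pi_1(M)$ acts almost freely on a leaf space.
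\end{prop}

\subsection{Leaf spaces}

We recall some standard facts; see~\cite{GO,Bar,Cal2}. If $M$ is as above, it is irreducible, the leaves in its universal cover form a leaf space, and the point stabilizers are the fundamental groups of the leaves in $M$.

Let $L$ be any leaf space. Write $x<y$ if a positively oriented embedded interval runs from $x$ to $y\ne x$. This is a partial order, and the interval is unique. Every point separates $L$ into two components. An end of an open interval may converge to several points. Their set $C$ is then called a \textit{cataclysm}, and we call the germ of that end the \textit{stem} of $C$. Only countably many points lie in cataclysms.

Detach each cataclysm $C$ from its stem, complete the stem by a new \textit{vertex} $v_C$, and join $v_C$ to each point of $C$ by an arc. The result is an oriented tree $\hat L$. Any two of its points are joined by a unique arc $[x,y]$, which is monotone apart from finitely many \textit{turns} at vertices. Finitely many points span a finite tree, branching only at vertices. A point of $\hat L$ that is not a vertex has the same stabilizer as some point of $L$. We often identify an interval of $L$ with its span in $\hat L$. A subset of $L$ is \textit{convex} if it contains $[x,y]\cap L$ whenever it contains $x$ and $y$.

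\begin{obs}\label{obs:move}
If $P,Q$ are compact nowhere dense subsets of an open interval, there are compactly supported homeomorphisms $s$ arbitrarily close to the identity with $s(P)\cap Q=\emptyset$. Indeed, cover $P$ by finitely many short disjoint open intervals, and in each of them compress $P$ into a gap of $Q$.
\end{obs}

The next lemma is a variant of results of Sacksteder and Levitt.

\begin{lem}[cf.~\cite{Sac,Lev}]\label{lem:measure}
Let $\Gamma$ act on $L$. Let $L_0\subset L$ be convex and the union of the translates of finitely many compact intervals. Let $F\subset L_0$ be non-empty, relatively closed and invariant. Then one of the following holds:
\begin{enumerate}[(a)]
\item some $g\in\Gamma$ maps a compact interval with endpoints in $F$ into its interior;
\item for some $y\in F$, no two distinct points of $\Gamma y$ are comparable;
\item some non-zero homomorphism $\chi:\Gamma\to\R$ kills every element that fixes a point of $L_0$ or preserves an interval in $L_0-F$.
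\end{enumerate}
\end{lem}

\begin{proof}
Suppose (a) and (b) fail. By compactness we may replace $F$ by a minimal non-empty closed invariant subset. It suffices to find an invariant additive length $m$ on the monotone arcs in the span of $L_0$ that is positive on some $[y,gy]$ with $y<gy$. The signed length of $[x,gx]$ is then independent of $x\in L_0$ and defines $\chi(g)$.

Call a compact interval in $L_0$ \textit{thick} if it contains infinitely many points of $F$. If there is none, let $m$ count points of $F$, with weight $\frac12$ at endpoints. Otherwise minimality gives:
\begin{itemize}
\item[$(*)$] given a thick interval, every point of $F$ has a neighborhood with a translate in the interior of that interval.
\end{itemize}
Choose thick intervals $J_n$, with endpoints in $F$, that shrink to a point $y$. Let $N_n(I)$ be the largest number of disjoint translates of $J_n$ in $I$. This is finite, since otherwise translates of $J_n$ would shrink to a point of $F$, and $(*)$ would give (a). The function $N_n$ is invariant, and additive up to an error of $1$.

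Let $I$ be thick. As $\Gamma y$ is dense in $F$, we have $N_n(I)\to\infty$. By $(*)$ and compactness, $N_n(I')/N_n(I)$ stays bounded for every $I'$. Hence the limit $m(I')$ of $N_n(I')/N_n(J_1)$ along a non-principal ultrafilter is finite, additive, invariant, and positive on thick intervals. Finally, if $y_1<y_2<y_3$ are translates of $y$, then $[y_1,y_3]$ is thick.
\end{proof}

\subsection{Spirals}

Let $\G$ be a co-oriented taut foliation of $M$, topologically transverse to a flow $\Phi$. Paths in leaves are lifted to nearby leaves along $\Phi$. Since $b_1(M)=0$, no leaf is compact.

A simple closed curve in a leaf $\lambda$ is \textit{non-bounding} if it bounds no compact subsurface of $\lambda$. A compact connected subsurface $\Sigma\subset\lambda$ is \textit{full} if no component of $\lambda-\Sigma$ is relatively compact in $\lambda$. Full subsurfaces exhaust $\lambda$. The group of a full subsurface is normally generated by its non-separating curves, together with its boundary curves if there are at least two. So non-bounding curves normally generate $\pi_1(\lambda)$.

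\begin{lem}\label{lem:nonbounding}
Closed lifts sufficiently near a non-bounding curve are non-bounding.
\end{lem}

\begin{proof}
Let $c\subset\lambda$ be non-bounding. Choose a finite union $\tau$ of positively oriented closed transversals that meets every leaf and misses $c$. Every point of $M$ is joined to $\tau$ by a chain of boundedly many plaques, so each component of $\lambda-c$ meets $\tau$ infinitely often.

Suppose closed lifts $c_n\to c$ bound compact subsurfaces $\Sigma_n$ of their leaves. We may assume that these all lie on the same side. For any $N$, take a path that leaves $c$ on this side, never returns to $c$, and passes through $N$ points of $\tau$. For large $n$ it lifts into $\Sigma_n$. Thus $|\Sigma_n\cap\tau|\to\infty$. But all these intersections have the same sign, so $|\Sigma_n\cap\tau|=|\mathrm{lk}(c_n,\tau)|=|\mathrm{lk}(c,\tau)|$ for large $n$, a contradiction.
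\end{proof}

A \textit{spiral} of a minimal set $\mathcal M$ is a non-bounding curve in a leaf of $\mathcal M$ whose holonomy is a contraction on one side, and on which $\mathcal M$ accumulates from that side. Compare the sawblades of~\cite{CD}.

\begin{lem}\label{lem:spiral}
Every minimal set has a spiral. Only countably many leaves contain spirals.
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:measure} to the whole leaf space, with $F$ the set of leaves over $\mathcal M$. Tautness excludes (b), and $b_1(M)=0$ excludes (c). Iterating the element in (a) gives a leaf $\lambda\subset\mathcal M$ and a loop whose holonomy moves points of $\mathcal M$ arbitrarily near $\lambda$, on some side. The loops that do not do so form a normal subgroup, so some non-bounding curve $c$ does.

If the holonomy $h$ of $c$ has no other fixed points nearby on this side, then $c$, suitably oriented, is a spiral. Otherwise there are components of the complement of $\Fix(h)$ that meet $\mathcal M$ and lie arbitrarily near $c$. By Lemma~\ref{lem:nonbounding}, the lift of $c$ through an endpoint of such a component is a spiral.

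Every spiral passes through an endpoint of a component of the complement of $\Fix(h)$, for one of countably many holonomy maps $h$. This gives the second claim.
\end{proof}

\subsection{Shears}

Choose one spiral in each minimal set. We use the spirals to absorb the ends of a perturbation, much as attracting holonomy is used in~\cite{ET}.

\begin{lem}\label{lem:shear}
Let $\Sigma\subset\lambda$ be full, and let $\delta$ be a properly embedded arc in $\Sigma$. If $\lambda$ contains a chosen spiral, assume that it lies in $\mathrm{int}(\Sigma)-\delta$. Then there are an open transversal $I_0$ through a point of $\delta$ and, for each compactly supported homeomorphism $s$ of $I_0$, a foliation $\G_s$ transverse to $\Phi$, with these properties.
\begin{enumerate}[(1)]
\item The plaques of $\G_s$ converge uniformly to those of $\G$ as $s\to\mathrm{id}$.
\item In a fixed neighborhood of $\Sigma$, holonomy along a path in $\Sigma$ changes by inserting $s^{\pm1}$ at each crossing with $\delta$. Other changes occur only if $\lambda$ contains a chosen spiral, and only on the contracting side of that spiral.
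\end{enumerate}
\end{lem}

\begin{proof}
The ends of $\delta$ lead into components $W_\pm$ of $\lambda-\Sigma$, possibly equal. The limit set of $W_\pm$ is non-empty, closed and saturated, so it contains a minimal set. Take a thin leafwise annulus $A_\pm$ beside the chosen spiral of that minimal set. Arrange that $A_+\cap A_-=\emptyset$, and that $A_\pm\subset\mathrm{int}(\Sigma)-\delta$ if $A_\pm\subset\lambda$.

A compact subset of a leaf meets a compact flow box in finitely many plaques. So if we flow $A_\pm$ a short way to the contracting side, the swept regions $A_\pm\times(0,\varepsilon)$ miss $\Sigma$ and each other. The minimal set accumulates on $A_\pm$ through this region, hence so does $W_\pm$. Therefore $W_\pm$ contains a properly embedded half-infinite band that spirals onto $A_\pm$. Extend $\delta$ through $W_\pm$ to a properly embedded line $\ell\subset\lambda$ with $\ell\cap\Sigma=\delta$, having a neighborhood $\ell\times[0,1]$ that ends in these two bands.

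Transport a short transversal $I_0$ over $\ell\times[0,1]$. If $I_0$ is short enough, it enters each band inside a fundamental domain of the contraction, and we get an embedding of $\ell\times[0,1]\times I_0$ in $M$ whose two ends accumulate only on $A_\pm$. Let $s_r$, $0\le r\le1$, be the linear isotopy from the identity to $s$. Replace each surface $\ell\times[0,1]\times\{t\}$ by $\ell\times\{(r,s_r(t)):0\le r\le 1\}$.

In a small flow box meeting $A_\pm$, this inserts a product of conjugates of $s_r$ whose supports are disjoint and shrink to a point. Such a product is an isotopy, and it tends to the identity with $s$. So we obtain a foliation satisfying (1). The closure of the modified region meets $\Sigma$ only near $\delta$ and in $A_\pm$, which gives (2).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:perturb}]
By~\cite{Cal1} we may assume that the given foliation $\mathcal F$ is transverse to a smooth flow $\Phi$. Choose finitely many boxes $D^2\times[-3,3]$, with $\Phi$ vertical and $\mathcal F$ horizontal, such that the sets $\mathrm{int}(D^2)\times(-1,1)$ cover $M$. Let $\mathcal X$ be the set of foliations whose plaque through $(0,t)$ in the $i$th box, for $|t|\le2$, is the graph of a function $u_i(\cdot,t)$, where $u_i$ is continuous and $|u_i(p,t)-t|<\varepsilon$. Give $\mathcal X$ the uniform topology on the $u_i$. Strict monotonicity in $t$ is a $G_\delta$ condition, and among strictly monotone tuples, agreement of plaques on overlaps is a closed condition. So $\mathcal X$ is a Baire space.

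Every point lies on a loop made of paths in plaques of $\mathcal F$ and positive flow segments, with at least one of the latter. By compactness this persists under small perturbations, and such loops can be tilted to closed transversals. So for small $\varepsilon$ all members of $\mathcal X$ are taut.

Holonomy maps between the central transversals of the boxes are specified by countably many itineraries, and depend continuously on the foliation. For holonomy maps $h,h'$ from a transversal to itself and a compact rational interval $I$, consider the two conditions:
\begin{itemize}
\item $h$ is defined near $I$ and is not the identity on $I$;
\item $h,h'$ are defined near $I$ and have no common fixed point in $I$.
\end{itemize}
These define countably many open subsets of $\mathcal X$. Choose $\G\in\mathcal X$ on the boundary of none of them.

\textbf{Step 1.} \textit{If $a$ is non-bounding, the fixed set of its holonomy $h_a$ is nowhere dense near $a$.} Otherwise Lemmas~\ref{lem:nonbounding} and~\ref{lem:spiral} give a non-bounding lift $a'$ with trivial holonomy, in a leaf with no spiral. Take a full $\Sigma$ containing $a'$ in its interior. Each component of $\Sigma-a'$ meets $\partial\Sigma$, so some proper arc $\delta$ crosses $a'$ once. Arbitrarily small shears along $\delta$ make $h_{a'}$ non-trivial on a fixed small interval. This contradicts the choice of $\G$.

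\textbf{Step 2.} \textit{Every leaf is a plane or an annulus.} Suppose $\lambda$ is neither. Let $a$ be the chosen spiral in $\lambda$ if there is one, and any non-bounding curve otherwise. Take a full $\Sigma$ of negative Euler characteristic containing $a$ in its interior. There is a non-separating proper arc $\delta\subset\Sigma$ missing $a$. Indeed, if $a$ does not separate $\Sigma$, band a parallel copy of $a$ to $\partial\Sigma$. If it does, both sides meet $\partial\Sigma$, and one side has positive genus or contains two components of $\partial\Sigma$.

Put a basepoint just past $\delta$ and join it to $a$ in $\Sigma-\delta$. Let $b$ be a based loop that crosses $\delta$ once, at its end. Let $P$ be the fixed set of $h_a$ in a small compact transversal about the basepoint. If $a$ is a spiral, $P$ misses its contracting side. So in either case a small shear leaves $P$ unchanged and replaces $h_b|_P$ by $s\circ h_b|_P$. By Step 1 and Observation~\ref{obs:move}, there are arbitrarily small $s$ with $s(h_b(P))\cap P=\emptyset$. But for $\G$ the basepoint is fixed by both $h_a$ and $h_b$. This again contradicts the choice of $\G$.

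Thus all stabilizers in the leaf space of $\G$ are cyclic. If $g\neq1$ fixed an open interval pointwise, a power of the core of some annular leaf would have trivial holonomy. So would the core itself, contrary to Step 1. The set $\Fix(g)$ is locally closed, hence nowhere dense, and the action is almost free.
\end{proof}

\section{Almost free actions give left orders}\label{sec:fold}

An \textit{axis} of a group acting on $L$ is an invariant open interval with no global fixed point. A \textit{slope} on $T\cong\Z^2$ is a non-zero homomorphism $\phi:T\to\R$, up to non-zero scalars. Translation numbers assign a slope $\phi$ to each axis of $T$: the elements with $\phi>0$ move all its points in one direction, and those with $\phi=0$ have fixed points on it.

\begin{defn}[cf.~\cite{BC2}]
Let $\Gamma$ be the fundamental group of a compact $3$-manifold bounded by incompressible tori. The conjugates of the boundary groups are called \textit{peripheral}. A \textit{slope system} $\phi$ assigns a slope $\phi_T$ to every peripheral $T$, compatibly with conjugation. A left order on $\Gamma$ \textit{detects} $\phi$ if, for every $T$, the elements with $\phi_T>0$ all have the same sign.
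\end{defn}

The space of left orders is compact, so a limit of detected slope systems is detected. This section is devoted to the next statement.

\begin{prop}\label{prop:hyperbolic}
Let $\Gamma$ be the fundamental group of an orientable hyperbolic $3$-manifold of finite volume, possibly closed, acting almost freely on a leaf space. Let $\phi$ be a slope system such that every axis of every peripheral $T$ has slope $\phi_T$. Then $\Gamma$ has a left order detecting $\phi$.
\end{prop}

Note that $\phi_T$ is arbitrary when $T$ has no axis.

\subsection{Axes and zigzags}

A \textit{zigzag} is a line in $\hat L$ with infinitely many turns in both directions. It meets $L$ in segments $I_j=[p_j,q_j]$, $j\in\Z$, with $p_j\le q_j$. Each pair $\{p_{2i-1},p_{2i}\}$ lies in a cataclysm with its stem below, and each pair $\{q_{2i},q_{2i+1}\}$ in one with its stem above.

\begin{lem}[cf.~\cite{Bar}]\label{lem:axes}
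Let $T$ act on a leaf space $L$.
\begin{enumerate}[(1)]
\item Two distinct axes of $T$ are disjoint. Each has an endpoint in $L$ that lies between the two and is fixed by $T$.
\item If $T\cong\Z^2$, every invariant germ of an end of an open interval is an end of an invariant open interval.
\item If $T\cong\Z^2$ has cyclic point stabilizers and no axis, then it preserves a zigzag and shifts its segments. The kernel of the shift is generated by a primitive element $\mu_T$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) An axis is spanned by the orbit of any of its points, so axes that meet coincide. If they are disjoint, all arcs from the first to the second leave the first at the same point of $\hat L$. That point is fixed, so it is the limit of an end. Either it lies in $L$, or it is a vertex $v_C$ and the arcs continue through one point of $C$, which is then fixed.

(2) Write $T=\langle u,v\rangle$. The claim is clear if common fixed points accumulate on the end. This happens whenever fixed points of $u$ and of $v$ both accumulate there: if $x\in\Fix(u)$ lies between two fixed points of $v$, then $v^nx$ converges to a common fixed point. So suppose $u$ has no fixed point near the end. For $x$ near the end, $\bigcup_n[u^nx,u^{n+1}x]$ is an axis of $u$, and $v$ preserves it by (1).

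(3) Suppose $v$ moves $x\in\hat L$, and let $m$ be the median of $v^{-1}x,x,vx$. Both $m$ and $vm$ lie on $[x,vx]$. If $m$ comes strictly first, $v$ translates along the line $\bigcup_n v^n[m,vm]$. Otherwise $v$ maps $[x,m]$ into $[x,vx]$ reversing the direction of that arc, and has a unique fixed point in $[x,m]$. If $u$ fixes $x$, it preserves this line or point. If $u$ fixes no point of $\hat L$, the same argument gives a line along which $u$ translates. That line is unique, as in (1), and so it is $T$-invariant.

Hence $T$ fixes a point of $\hat L$, or preserves a line along which one of its elements translates. A fixed point would be a vertex, and (2) applied to its stem would give an axis. A line without turns would be an axis. So the line is a zigzag. Since $T$ commutes with a translation, it acts on the segments by shifts.
\end{proof}

\subsection{Folds}

\begin{lem}\label{lem:fold}
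Consider a family of pairwise disjoint subsets of a leaf space $L$, each contained in a cataclysm with its stem below. For each point $x$ of these sets, let $f_x:[0,1)\to L$ be an increasing embedding with $f_x(0)=x$. Identify $f_x(s)$ with $f_y(s)$ whenever $x,y$ lie in the same set. Then the quotient $L'$ is a leaf space, and $L\to L'$ is an orientation-preserving local homeomorphism. The same holds with the orientation reversed.
\end{lem}

\begin{proof}
We first show that distinct comparable points are not identified. Otherwise take a shortest chain $u_0,\dots,u_k$ joining two such points, where $u_{j-1}=f_{a_j}(s_j)$ and $u_j=f_{b_j}(s_j)$ with $a_j\ne b_j$. Choose a minimal point among all $a_j,b_j$, and let $C$ be the set of the family that contains it. All points of $C$ have the same points below them, so no $a_j$ or $b_j$ is strictly below a point of $C$.

For $a\in C$, let $L_a$ consist of $a$ and the component of $L-\{a\}$ on its upper side. These sets are disjoint. An increasing interval cannot leave $L_a$, and can enter it only from strictly below $a$. Hence $u_{j-1}\in L_a$ if and only if $a_j\in L_a$, and likewise for $u_j$ and $b_j$. If step $j$ does not use $C$, then $a_j$ and $b_j$ lie in the same component of $L-\{a\}$, so this step neither enters nor leaves $L_a$.

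If only step $i$ uses $C$, then $u_0\in L_{a_i}$ and $u_k\in L_{b_i}$ are incomparable. So let $i<j$ be successive steps using $C$. Then $u_{j-1}\in L_{b_i}$, which forces $a_j=b_i$. Thus $u_i$ and $u_{j-1}$ both lie in the image of $f_{b_i}$. If they differ, they are joined by a shorter chain. If they agree, steps $i,\dots,j$ can be replaced by at most one step. Both cases contradict minimality.

Each identification $f_yf_x^{-1}$ extends, by the identity on the stem, to a homeomorphism of open intervals. So the quotient map is open, and being injective on intervals it is a local homeomorphism. A loop in $L'$ lifts to finitely many paths whose ends are joined by chains of identifications. Each identification is realized by a path that descends from $f_x(s)$ into the stem and ascends to $f_y(s)$, and the image of this path in $L'$ retraces itself. So every loop in $L'$ is homotopic to the image of a loop in $L$, and $L'$ is simply connected.
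\end{proof}

The gluing maps will be built from the following actions.

\begin{obs}\label{obs:model}
Let $E$ be $\Z$ or $\Z^2$, and let $\phi:E\to\R$ be a homomorphism with $\phi(\mu)\ne0$. Any action of $\langle\mu\rangle$ on an interval $J$ extends to $E$ as follows. Let $E$ fix $\Fix(\mu)$ pointwise, and identify each complementary component with $\R$. If $\phi$ is injective, let $E$ act there by translations through $\phi$. Otherwise write $E=\langle b,t\rangle$ with $\ker\phi=\langle b\rangle$. Let $t$ be the unit translation, and let $b$ commute with it and have fixed set $\Z$. In both cases $\mu$ has no fixed point, so the identification can be chosen to match the given action of $\mu$. Each component is then an axis of slope $\phi$, on which all stabilizers are trivial except for countably many cyclic ones.
\end{obs}

Let $\Gamma$ act on $L$. A \textit{model} consists of such $\mu\in E\subset\Gamma$ and $J$, together with $\mu$-equivariant increasing embeddings $f_1,\dots,f_m:J\to L$. It defines a $\Gamma$-graph $\Theta$ with vertex set $L\sqcup(\Gamma\times_EJ)$. For each $j$ and each $[g,s]\in\Gamma\times_{\langle\mu\rangle}J$, there is an edge from $[g,s]\in\Gamma\times_EJ$ to $gf_j(s)$. The edge is \textit{rigid} if $\mu s=s$, and \textit{flexible} otherwise. A vertex of $\Theta$ is \textit{marked} if its stabilizer is non-trivial. Both ends of a rigid edge are marked. For several models, take the union of their graphs along $L$.

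The next proof is a Baire argument of the kind used for generic homeomorphisms of the circle in~\cite{Ghy}.

\begin{lem}\label{lem:generic}
Suppose stabilizers in $L$ are trivial outside a meager set. Given finitely many models, the $f_j$ can be reparametrized, equivariantly and without change on $\Fix(\mu)$, so that:
\begin{enumerate}[(1)]
\item no path of flexible edges joins two distinct marked vertices;
\item a component of $\Theta$ without marked vertices has cyclic stabilizer;
\item the points of $L$ whose component has non-trivial stabilizer form a meager set.
\end{enumerate}
\end{lem}

\begin{proof}
The flexible edges form a Hausdorff $1$-manifold $Z$, on which $\Gamma$ acts freely and properly discontinuously. The endpoint maps $p,q$ are local homeomorphisms to a $1$-manifold in which each $\Fix(g)$, $g\ne1$, is nowhere dense. Let $\mathcal H$ be the Polish group of equivariant homeomorphisms of $Z$ that preserve each component and its orientation. Reparametrizing by $k\in\mathcal H$ replaces $q$ by $q\circ k$.

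Consider the quotient by $\Gamma$ of the graph with only the flexible edges. The \textit{complexity} of a connected subgraph is its first Betti number plus its number of marked vertices. We find $k$ for which every component has complexity at most one, and those of complexity one come from a meager set. This suffices. A quotient component with a marked vertex is then a tree with just one such vertex, which gives (1). Over any other quotient component the stabilizer is its fundamental group, which gives (2) and (3).

A finite connected subgraph with edges represented by $s_1,\dots,s_n\in Z$ is recorded by finitely many equations $u=gv$, with $u,v\in\{p(s_i),q(ks_i)\}$ and $g\in\Gamma$. A marked vertex contributes an equation $u=gu$ with $g\ne1$. Regard each $s_i$ as an unknown in a compact interval $Z_i$ from a fixed countable basis, where the $Z_i$ embed disjointly in $Z/\Gamma$. There are countably many such \textit{systems}. For each system and each basic interval $I\subset Z_1$, take the interiors in $\mathcal H$ of the sets
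\[
\{k:\text{there is no solution}\},\qquad \{k:\text{some }s_1\in I\text{ extends to no solution}\}.
\]
Choose $k$ on the boundary of none of these open sets.

Near a given solution, take the $Z_i$ so small that each equation takes place in a single open interval, for all parameters near $k$. The solution set is then compact, each coordinate determines the others through local homeomorphisms, and both displayed conditions are open near $k$.

For a system of complexity one, the solutions are nowhere dense in each coordinate. This is clear if there is a marked vertex. Otherwise let $s_1$ lie on the cycle. The system implies $k(s_1)=\theta(s_1)$, where $\theta$ does not depend on $k$ near $Z_1$. If the solutions filled an interval $I\subset Z_1$, arbitrarily small changes of $k$ on $I$ would destroy this property, contrary to the choice of $k$. The claim about meagerness follows, since there are countably many systems.

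Finally, suppose there is a connected subgraph of complexity at least two, and take a minimal one. Delete an edge $s_1$. By minimality, each end of this edge lies in a remaining component of complexity exactly one. So the system implies $s_1\in P$ and $k(s_1)\in Q$, where $P,Q$ are compact, nowhere dense, and independent of $k$ near $Z_1$. By Observation~\ref{obs:move}, arbitrarily small changes of $k$ near $Z_1$ remove all solutions. This contradicts the choice of $k$.
\end{proof}

By (1), the marked vertices of a component of $\Theta$ are joined to one another by rigid edges. If there are any, the component has the same stabilizer as the subgraph that they span.

\subsection{Admissible actions}

For the rest of the section, $\Gamma$ and $\phi$ are as in Proposition~\ref{prop:hyperbolic}. Every non-trivial element of $\Gamma$ lies in a unique maximal abelian subgroup, which is malnormal and is cyclic or peripheral. In particular, for an action with abelian stabilizers:
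\begin{itemize}
\item[$(\dagger)$] if $\mu\neq1$ fixes both $y$ and $gy$, then $g$ lies in the maximal abelian subgroup containing $\mu$.
\end{itemize}
Since detection is a closed condition, we may assume $\phi_T(\mu_T)\ne0$ for every peripheral $T$ without an axis.

\begin{defn}
An action of $\Gamma$ on a leaf space is \textit{admissible} if:
\begin{enumerate}
\item[(A1)] every stabilizer is cyclic or peripheral, and stabilizers are trivial outside a meager set;
\item[(A2)] every peripheral $T$ has an axis, and all its axes have slope $\phi_T$.
\end{enumerate}
\end{defn}

\begin{obs}\label{obs:A2}
An orientation-preserving local homeomorphism $L\to L'$ of leaf spaces embeds every interval. If it is equivariant, it sends axes to axes of the same slope. Suppose that all axes of $T$ in $L$ and in the models under consideration have slope $\phi_T$, that there is at least one, and that the model intervals embed equivariantly in $L'$. To verify (A2) for $T$ in $L'$, it is enough to check that both germs at each $T$-fixed point come from $T$-invariant germs in $L$ or in a model. Indeed, by Lemma~\ref{lem:axes}(1) any further axis would end at a fixed point. By Lemma~\ref{lem:axes}(2) it would then overlap, and hence equal, one of the known axes.
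\end{obs}

\begin{lem}\label{lem:exists}
The group $\Gamma$ has an admissible action.
\end{lem}

\begin{proof}
Start with the almost free action. We treat simultaneously one representative $T$ of each conjugacy class of peripheral subgroups without an axis. If there is none, the action is already admissible.

Let $I_j=[p_j,q_j]$ be the segments of a zigzag of $T$, put $\mu=\mu_T$, and write $T=\langle\mu,t\rangle$ with $tI_j=I_{j+m}$, $m>0$. By $(\dagger)$, the fixed points of $\mu$ in $I_1\cup\dots\cup I_m$ lie in distinct $\Gamma$-orbits and have stabilizer $\langle\mu\rangle$. We may blow up any of these orbits to an orbit of intervals, letting $\mu$ act on the new interval in any way with nowhere dense fixed set. The action stays almost free, and axes keep their slopes.

In this way, first make each $I_j$ non-degenerate. Then, for $1\le j\le m$, insert copies of $I_1,\dots,I_{j-1}$ at $p_j$ and copies of $I_{j+1},\dots,I_m$ at $q_j$. Now there are $\mu$-equivariant increasing homeomorphisms $f_j:J\to\mathrm{int}(I_j)$, $1\le j\le m$, from a single open interval $J$. Extend the action on $J$ to $T$ by Observation~\ref{obs:model}, using $\phi_T$, and apply Lemma~\ref{lem:generic}. Define $f_j$ for all $j$ by $f_{j+m}=t\circ f_j\circ t^{-1}$. The rigid edges form disjoint stars centered at points of $\Gamma\times_TJ$, and the stabilizers of these stars are conjugates of $T$. Each translate of a $p_j$ or $q_j$ is the only marked vertex in its component of $\Theta$.

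Apply Lemma~\ref{lem:fold} to the translates of the pairs $\{p_{2i-1},p_{2i}\}$, folding the intervals $[p_j,q_j)$ by means of the $f_j$. The translates of the $q_j$ stay distinct, by the last sentence of the previous paragraph. So we can apply Lemma~\ref{lem:fold} again to the translates of the pairs $\{q_{2i},q_{2i+1}\}$, folding the intervals $(p_j,q_j]$.

The points of the resulting leaf space are the components of $\Theta$, except that the two components containing each of these pairs are merged. The merged points have cyclic stabilizers. Thus (A1) holds. Every point with peripheral stabilizer lies inside a translate of a model interval, so (A2) follows from Observation~\ref{obs:A2}.
\end{proof}

By a \textit{quotient} of an action on $L$ we mean an equivariant, surjective, orientation-preserving local homeomorphism from $L$ to a leaf space.

\begin{lem}\label{lem:maximal}
There is an admissible action with no proper admissible quotient.
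\end{lem}

\begin{proof}
Fix an admissible $L$, and order its admissible quotients by inclusion of their equivalence relations. By Zorn's lemma it suffices to show that the union of a chain is admissible.

For intervals $I,I'$ in a countable basis of $L$, each relation restricts on $I\times I'$ to the graph of a map defined on an open subset of $I$. These open sets increase along the chain. By second countability, the union of the chain is the union of an increasing sequence of its members.

Let $L'$ be the quotient by the union. The map $L\to L'$ is open and injective on intervals, and every loop in $L'$ lifts to a loop at some stage. So $L'$ is a leaf space. A stabilizer in $L'$ is an increasing union of stabilizers from the sequence. It is abelian, hence finitely generated, hence attained at some stage. This gives (A1), because the sequence is countable, and (A2), by the argument of Observation~\ref{obs:A2}.
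\end{proof}

From now on $L$ denotes an action as in Lemma~\ref{lem:maximal}.

\begin{lem}\label{lem:roots}
Let $x$ lie in a cataclysm $C$ and have stabilizer $A\ne1$. Let $E_C$ be the stabilizer of $C$ in the maximal abelian subgroup containing $A$. Then either $A=E_C$, or $E_C$ is peripheral and $A=\ker\phi_{E_C}$.
\end{lem}

\begin{proof}
First suppose $E_C$ has finite index in a peripheral group $T$. We claim that $E_C=T$. By (A1), every point fixed by $E_C$ is fixed by $T$. If such points accumulate on the end defining the stem of $C$, then $T$ preserves the stem. Otherwise the stem is an end of an axis $I$ of $E_C$, by Lemma~\ref{lem:axes}(2). If $tI\neq I$ for some $t\in T$, then $I$ has an endpoint fixed by $E_C$, and hence by $t$. So $tI$ meets $I$, contrary to Lemma~\ref{lem:axes}(1). This proves the claim.

Now suppose the lemma fails. Then $A=\langle\mu\rangle$ is cyclic, and there is a group $E$ with $A\subsetneq E\subset E_C$ which is either cyclic, or peripheral with $\phi_E(\mu)\ne0$. Indeed, take $E=\ker\phi_{E_C}$ if $E_C$ is peripheral and $\phi_{E_C}(\mu)=0$, and $E=E_C$ otherwise.

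Assume that the stem of $C$ is below; the other case is symmetric. For $x'$ slightly above $x$, the set $J=\bigcup_n\mu^n[x,x')$ is a half-open interval. Let $E$ act on a copy of $J$ as in Observation~\ref{obs:model}, using $\phi_E$ if $E$ is peripheral. Let $f:J\to L$ be the inclusion, reparametrized by Lemma~\ref{lem:generic}. The sets $gEx$, for $gE\in\Gamma/E$, are disjoint because $A\subset E$. Fold them by Lemma~\ref{lem:fold}, using the embedding $ge\circ f\circ e^{-1}$ at the point $gex$. We get a proper quotient $L'$ whose points are the components of $\Theta$.

The rigid edges form stars centered at the points $[g,s]$ with $\mu s=s$. These stars are disjoint. To see this, suppose $gf(s)=f(s')$ with $s,s'\in\Fix(\mu)$, and choose $e\in E-A$. By $(\dagger)$, $g$ commutes with $e$, so it carries $[f(s),ef(s)]$ to $[f(s'),ef(s')]$. Each of these arcs has exactly one turn, where it passes from $x$ to $ex$. Hence $gx=x$, so $g\in A$ and $s=s'$.

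The stabilizer of each star is therefore a conjugate of $E$, and Lemma~\ref{lem:generic} gives (A1) for $L'$. A new point with peripheral stabilizer occurs only if $E$ is peripheral, and up to translation it lies in the image of $J$. Its germs come from $J$ or from the stem of $C$, so Observation~\ref{obs:A2} gives (A2). This contradicts the maximality of $L$.
\end{proof}

\subsection{Constructing the order}

The first step follows the relative Burns--Hale argument of Antol\'in, Dicks and \v Suni\'c~\cite{ADS}.

\begin{lem}\label{lem:cataclysm}
Let $C$ be a cataclysm whose stabilizer $H$ has infinite index in $\Gamma$. Then $C$ has an $H$-invariant total order with the following property. If $T\subset H$ is peripheral and does not fix $y\in C$, then all $ty$ with $\phi_T(t)>0$ lie strictly on the same side of $y$.
\end{lem}

\begin{proof}
The $H$-orbits in $C$ can be placed one after another, so it suffices to order one orbit $H/A$.

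\textbf{Claim.} If $A\subsetneq H'\subset H$ and $H'$ is finitely generated, then some non-zero homomorphism $\psi:H'\to\R$ kills $A$ and restricts to a multiple of $\phi_T$ on each peripheral $T\subset H'$.

If $H'$ is abelian, this is clear for $A=1$ and follows from Lemma~\ref{lem:roots} for $A\neq1$. Otherwise take a compact core $W$ of $\mathbb H^3/H'$, with one boundary torus for each of its $k$ cusps of rank two~\cite{McC}. As $H'$ is non-abelian and has infinite covolume, $\partial W$ also has a component of genus at least two. So $b_1(H')\ge\frac12b_1(\partial W)\ge k+2$. The slopes impose at most $k$ linear conditions on $\psi$. Since $A$ is cyclic or peripheral, killing it imposes at most one more. This proves the claim.

Let $X\subset H$ be finite and symmetric, and contain generators of $A$. Put $X_0=X$. As long as $\langle X_i\rangle\ne A$, choose $\psi_i$ on $\langle X_i\rangle$ by the claim, and put $X_{i+1}=X_i\cap\ker\psi_i$. This process ends. For $g\in X-A$ let $\epsilon_X(g)$ be the sign of the first non-zero $\psi_i(g)$, and set $\epsilon_X=0$ on $X\cap A$.

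Let $X$ exhaust $H$, and take a subsequential limit $\epsilon:H\to\{0,\pm1\}$. It vanishes exactly on $A$ and satisfies $\epsilon(g^{-1})=-\epsilon(g)$. Also $\epsilon(gh)=1$ whenever $\epsilon(g),\epsilon(h)$ are non-negative and not both zero. Declaring $gA<hA$ when $\epsilon(g^{-1}h)=1$ gives an invariant total order.

Let $T\subset H$ be peripheral with $T\ne A$. Once $X$ contains generators of $T$, the first $\psi_i$ that does not kill $T$ is a non-zero multiple of $\phi_T$ there. So $\epsilon$ is a non-zero constant on $\{\phi_T>0\}$. For $y=hA$, apply this to $h^{-1}Th$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:hyperbolic}]
Call a vertex of $\hat L$ \textit{exceptional} if its orbit is finite. No finite-index subgroup of $\Gamma$ fixes a point of $L$, so an arc between two exceptional vertices leaves each along its stem. We can therefore choose $x\in L$, with trivial stabilizer, lying in the stem direction from every exceptional vertex. (Take $x$ between two of them, or in the stem if there is only one.) The same then holds for all translates of $x$, so arcs between points of $\Gamma x$ avoid the exceptional vertices. Order the other cataclysms equivariantly by Lemma~\ref{lem:cataclysm}.

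We now use the count of Dicks and \v Suni\'c~\cite{DS}; compare~\cite{Zh2}. At each point in the span of $\Gamma x$, order the directions by putting the upward ones before the downward ones, and using the order of $C$ at $v_C$. For $y\ne y'$, subdivide $[y,y']$ into monotone arcs. Count $+1$ for each ascending arc and $-1$ for each descending arc. At each subdivision point, count $+1$ if the direction to $y$ precedes the direction to $y'$, and $-1$ otherwise. The total $n(y,y')$ is independent of the subdivision, odd, antisymmetric and $\Gamma$-invariant. For three distinct points,
\[
n(y,y')+n(y',y'')+n(y'',y)=\pm1.
\]
Indeed, everything cancels except at the median, where we compare either one pair of directions or all three pairs from an ordered triple. Hence the relation $n(y,y')>0$ is an invariant total order on $\Gamma x$, that is, a left order on $\Gamma$.

It remains to show that $n(x,tx)$ has constant sign on $\{\phi_T>0\}$, for each peripheral $T$. Let $U\subset\hat L$ be the union of the axes and the fixed points of $T$. It meets every arc in a closed set. This is because a limit of fixed points along an arc is fixed, so is the limit of an end of an axis, and distinct axes are separated by fixed points. Let $p$ be the first point of $U$ on an arc from $x$ to $U$.

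Suppose $p$ lies on an axis. For $\phi_T(t)>0$ we have $[x,tx]=[x,p]\cup[p,tp]\cup t[p,x]$. The contributions of the outer arcs cancel. The rest depends only on the direction in which $t$ moves $p$, which is independent of $t$ by (A2).

Suppose instead that $p$ is fixed by $T$. The direction from $p$ to $x$ is not $T$-invariant. Otherwise it would begin with a pointwise fixed arc or, by Lemma~\ref{lem:axes}(2), with an invariant interval, and both lie in $U$. So $p=v_C$ for some $C$, and this direction leads to a point $y\in C$ that $T$ does not fix. In particular $v_C$ is not exceptional. For $\phi_T(t)>0$, the sign of $n(x,tx)$ is given by comparing $y$ with $ty$ in $C$. It is constant by Lemma~\ref{lem:cataclysm}.
\end{proof}

\section{Orders on the JSJ pieces can be glued}\label{sec:JSJ}

Let $M$ be an irreducible rational homology sphere with non-trivial JSJ decomposition, and let $\pi_1(M)$ act almost freely on $L$. By Lemma~\ref{lem:axes}, the group of each JSJ torus either has exactly one axis, or has no axis and preserves a zigzag. The Seifert pieces are handled by the following statement.

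\begin{prop}\label{prop:seifert}
Let $S$ be a Seifert piece of $M$.
\begin{enumerate}[(1)]
\item If a boundary group $T$ of $S$ has no axis, then the piece on the other side of that torus is hyperbolic.
\item Some left order on $\pi_1(S)$ detects a slope system that agrees with the slopes of all the axes of peripheral subgroups.
\end{enumerate}
\end{prop}

\subsection{Seifert pieces}

Put $\Gamma=\pi_1(S)$, and let $z$ be the fiber class. Since $b_1(M)=0$, the underlying surface of the base is a punctured sphere or a punctured projective plane. In the first case, $\Gamma$ is generated by a central element $z$ and elements $x_i,d_j$, with relations
\[
x_i^{a_i}=z^{b_i},\qquad \textstyle\prod x_i\prod d_j=1.
\]
In the second case there is a further generator $c$ with $czc^{-1}=z^{-1}$, and the last relation becomes $c^2\prod x_i\prod d_j=1$. The boundary groups are $\langle z,d_j\rangle$. A slope is \textit{vertical} if it kills $z$.

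\begin{proof}[Proof of Proposition~\ref{prop:seifert}]
(1) We show that $\mu_T$ is the fiber of a Seifert fibration of $S$. If $z\ne\mu_T^{\pm1}$, then $z$ translates along the zigzag. A zigzag has no limit point in $\hat L$, so $z$ has no fixed point there, and it translates along no other line. Thus $\Gamma$ preserves the zigzag and acts on its segments with cyclic kernel. It follows that $\Gamma$ is virtually $\Z^2$, and $S$ is the twisted $I$-bundle over the Klein bottle. Now $\langle\mu_T\rangle$ is normal in $\Gamma$, so $\mu_T$ is the fiber of one of its two fibrations. If both sides of the torus were Seifert pieces, their fibrations would therefore match, contradicting the minimality of the JSJ decomposition.

(2) The group $\Gamma$ is left-orderable~\cite{BRW}. So the order on any left-ordered quotient extends lexicographically to $\Gamma$. For a planar base, map $\Gamma$ to $\R$ by $z\mapsto1$ and $d_j\mapsto r_j$, where the $r_j$ are arbitrary subject to $\sum r_j=-\sum b_i/a_i$. Taking limits, we can prescribe arbitrary slopes on all boundary tori but one, or on all of them if at least two of the slopes are vertical.

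For a non-orientable base, map $\Gamma$ to the lexicographically ordered group $\R\rtimes\Z$, where the generator of $\Z$ acts by $-1$. Send $c$ to $(0,1)$, $z$ to $(1,0)$, $x_i$ to $(b_i/a_i,0)$, and $d_j$ to an arbitrary $(r_j,0)$ for $j\ge2$. The image of $d_1$ then has second coordinate $-2$. Taking limits, we can prescribe arbitrary slopes provided one of them is vertical. (Compare~\cite{BC1}.)

These constructions prove (2) unless every boundary group has an axis and the number of vertical slopes is at most one (planar base) or zero (non-orientable base). In this remaining case we show that all peripheral subgroups have the same axis. That axis is then $\Gamma$-invariant. Ordering $\Gamma$ by the orbit of one of its points, and then by an order on the stabilizer, detects the required slopes.

Let $L_0$ be the convex hull of all the axes. Since $\Gamma$ is finitely generated, $L_0$ is the union of the translates of finitely many compact intervals. The element $z$ preserves each axis, and each monotone segment of the bridge between two disjoint axes. So $zx$ is equal or comparable to $x$ for all $x\in L_0$, and $F=\Fix(z)\cap L_0$ is closed in $L_0$. It is also invariant. Suppose $F\ne\emptyset$, and apply Lemma~\ref{lem:measure}.

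In case (a), iterating $g$ gives a point of $F$ fixed by $g$. Its stabilizer is cyclic, so a non-trivial power of $g$ is a power of $z$ and fixes $F$ pointwise, which is absurd. In case (c), $\chi$ kills $z$. It also kills each boundary group with non-vertical slope, whose axis misses $F$. The presentation then forces $\chi=0$, a contradiction.

In case (b), every interval contains at most one point of $\Gamma y$, so the axes miss $\Gamma y$. The components of $L-\Gamma y$ are the vertices of a simplicial tree with edge set $\Gamma y$. Edge stabilizers are cyclic, so each peripheral subgroup fixes exactly one vertex, the one containing its axis. If $\Gamma$ fixed no vertex, $S$ would contain a closed essential surface with fundamental group inside an edge stabilizer~\cite[\S2.3]{CS}, which is impossible. So all the axes lie in one component of $L-\Gamma y$, contrary to $y\in L_0$.

Hence $F=\emptyset$. Each peripheral axis is then an axis of $\langle z\rangle$, and they all coincide by Lemma~\ref{lem:axes}(1).
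\end{proof}

\subsection{Proof of the main theorem}

We use the following criterion, due to Bludov and Glass for amalgams and to Chiswell in general.

\begin{thm}[\cite{BG,Chi}]\label{thm:BG}
Suppose each vertex group in a graph of groups has a non-empty conjugation-invariant set of left orders, and the two sets of orders induced on each edge group coincide. Then the fundamental group is left-orderable.
\end{thm}

The next lemma is essentially due to Boyer and Clay. We include a proof in the form needed here.

\begin{lem}[cf.~\cite{BC2}]\label{lem:four}
If a slope system $\phi$ is detected, then the orders detecting it restrict to all the orders of slope $\phi_T$ on each peripheral $T$.
\end{lem}

\begin{proof}
If $\phi_T$ is injective, there are two such orders, and they are opposite. Otherwise $\ker\phi_T=\langle\mu\rangle$, and we must also be able to choose the sign of $\mu$ independently. Given an order detecting $\phi$, let $P=\{g:g<\mu^n\text{ for some }n\in\Z\}$. The translates of $P$ are linearly ordered by inclusion, and the stabilizer of $P$ in $T$ is $\langle\mu\rangle$. Define two new left orders by declaring $g$ positive if $gP\supsetneq P$, or if $gP=P$ and $g^{\pm1}>1$. On $T$ they differ exactly on $\langle\mu\rangle$.

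Both orders detect $\phi$. This is clear on a peripheral $T'$ that preserves $P$. For any other $T'$, choose $h\in P$ and $t_0\in T'$ with $t_0h\notin P$. Choose the sign of $\phi_{T'}$ so that $\phi_{T'}(t)>0$ implies $th>h$. For such $t$ and large $n$ we have $t^nh>t_0h$. So $t^nP\supsetneq P$, and hence $tP\supsetneq P$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The manifold $M$ is irreducible or is $S^1\times S^2$. If $b_1(M)>0$, its group is left-orderable by~\cite{BRW}. If $M$ is a Seifert fibered rational homology sphere, it is not an L-space~\cite{OS,Bow,KR}, and so its group is left-orderable by~\cite{BGW}.

In all other cases, Proposition~\ref{prop:perturb} gives an almost free action. If $M$ is hyperbolic, apply Proposition~\ref{prop:hyperbolic}. Otherwise, by geometrization, $M$ has a non-trivial JSJ decomposition into Seifert and hyperbolic pieces, and all its tori separate. Give each torus with an axis the slope of that axis. A torus without an axis is adjacent to at most one Seifert piece, by Proposition~\ref{prop:seifert}(1). Give it the slope supplied by Proposition~\ref{prop:seifert}(2) if there is such a piece, and any slope if not.

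By Propositions~\ref{prop:hyperbolic} and~\ref{prop:seifert}, the resulting slope system is detected on every piece. The set of all orders that detect it on a given piece is conjugation-invariant. By Lemma~\ref{lem:four}, these sets satisfy the hypothesis of Theorem~\ref{thm:BG}.
\end{proof}

\section{$(1,1)$-knots}\label{sec:knots}

Li~\cite{Li} proved that a closed, orientable, irreducible $3$-manifold of Heegaard genus two with left-orderable fundamental group has a co-oriented taut foliation. Theorem~\ref{thm:main} supplies the converse.

\begin{cor}\label{cor:genus2}
A rational homology sphere of Heegaard genus at most two has a co-oriented taut foliation if and only if its fundamental group is left-orderable.
\end{cor}

\begin{proof}
If the manifold is reducible or has genus at most one, it is $S^3$ or a connected sum of lens spaces, and has neither property. Otherwise use~\cite{Li} and Theorem~\ref{thm:main}.
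\end{proof}

Every surgery on a $(1,1)$-knot has Heegaard genus at most two. So if it is an L-space, it has no co-oriented taut foliation and its group is not left-orderable.

\begin{proof}[Proof of Theorem~\ref{thm:knots}]
If the diagram is incoherent, then (3) holds by Theorem~\ref{thm:LN}. This implies (2) by~\cite{OS,Bow,KR}, and (4) by Theorem~\ref{thm:main}. If the diagram is coherent, then $Y$ is an L-space by Theorem~\ref{thm:LN}, so (2), (3) and (4) all fail.
\end{proof}

\begin{cor}
Let $Y$ be a surgery on a $(1,1)$-knot in $S^3$, or on a $(1,1)$-knot in a lens space with an incoherent reduced diagram. Then conditions (2), (3) and (4) of Theorem~\ref{thm:knots} are equivalent for $Y$. In particular, every non-trivial surgery on a hyperbolic two-bridge knot has left-orderable fundamental group.
\end{cor}

\begin{proof}
By the above, only (2)$\Rightarrow$(3) is needed. For incoherent diagrams, all non-trivial surgeries have co-oriented taut foliations by~\cite{Lyu}. For $(1,1)$ L-space knots in $S^3$ the implication follows from~\cite{Nie1,Nie2}. Finally, hyperbolic two-bridge knots are $(1,1)$-knots with no non-trivial L-space surgery.
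\end{proof}

For coherent diagrams in lens spaces we do not prove (2)$\Rightarrow$(3), which is Conjecture 4.5 of~\cite{LN}. By Corollary~\ref{cor:genus2}, it is now the only part of the L-space conjecture that remains for surgeries on $(1,1)$-knots.

\end{document}
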